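\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title[]{Serving random requests in a metric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{68W27, 60C05, 49Q22}

\begin{abstract}
There are $n$ servers at fixed points of a metric space, and $n$ requests appear one after another at independent random points with a common law. Each request must be given an unused server immediately, at a cost equal to their distance. We compare the total cost $\ALG$ with the cost $\OPT$ of the best matching in hindsight, and give a strategy for which
$$\E[\ALG]\leq 15\,\E[\OPT]$$
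in every metric space. The strategy does not know the law of the requests. If the law is known, $15$ can be replaced by $7$. Earlier general bounds on this ratio were $O(\ln n)$ for an unknown law (Raghvendra) and $O((\ln\ln\ln n)^2)$ for a known one (Gupta, Guruganesh, Peng \& Wajc), and the latter authors left open whether it is bounded. The proof views the unused servers as the cards remaining in a shuffled deck.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Taxis and passengers} A dispatcher has $n$ parked taxis and will receive $n$ calls. Each caller must be assigned a taxi on the spot, and each taxi can be used once. Formally, there are \emph{servers} at points $s_1,\dots,s_n$, not necessarily distinct, of a complete separable metric space $(V,d)$. \emph{Requests} $X_1,\dots,X_n\in V$ are revealed in order, and $X_t$ must be assigned an unused server $j_t$ before $X_{t+1}$ is seen. The costs of the dispatcher and of someone who knows the future are
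$$\ALG=\sum_{t=1}^n d(X_t,s_{j_t})\qquad\mbox{and}\qquad \OPT=\min_{\pi}\sum_{t=1}^n d(X_t,s_{\pi(t)}),$$
where $\pi$ runs over the permutations of $[n]=\{1,\dots,n\}$. A strategy has \emph{ratio} $C$ if $\E[\ALG]\leq C\,\E[\OPT]$ on every instance. How small can the ratio be?

If an adversary chooses the requests, the best deterministic ratio is $2n-1$ \cite{KP,KMV}. Randomized strategies achieve $O(\ln^2 n)$ \cite{BBGN} and cannot do better than order $\ln n$ \cite{MNP}. It is therefore natural to assume that the requests are independent samples from a probability measure $\mu$, which we always take to have a finite first moment. This model is well understood in several Euclidean settings, mostly under uniformity or smoothness assumptions on $\mu$; see \cite{BFP,CKKZ,Kanoria,LVY,YY}. Our interest is in arbitrary $V$ and $\mu$.

\subsection{Results.} We begin with the two best general results that we know of. In the first, the locations of the requests are arbitrary and only their order is random. We write $H_n=1+\dots+1/n$.

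\begin{thm}[Raghvendra \cite{R}]
For an unknown list of requests presented in uniformly random order, the optimal ratio is $2H_n-1+o(1)$.
\end{thm}

Independent samples arrive in random order, so this gives a logarithmic ratio when $\mu$ is unknown. The lower bound concerns draws \emph{without} replacement from a fixed list. It does not transfer to independent draws, whose fluctuations also make $\OPT$ larger. The second result shows that the logarithm can be beaten if $\mu$ is given.

\begin{thm}[Gupta, Guruganesh, Peng \& Wajc \cite{GGPW}]
For independent requests with a known law, there is a strategy with ratio $O((\ln\ln\ln n)^2)$. On tree metrics its ratio is at most $9$.
\end{thm}

Whether a bounded ratio is possible in every metric space was left open in \cite{GGPW}. We show that it is, even with no information about $\mu$.

\begin{thm}[Main Result]
There is a randomized strategy, not depending on $\mu$, such that for all $(V,d)$, all $s_1,\dots,s_n$ and independent requests with any common law $\mu$,
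\begin{equation}\label{main}
\E[\ALG]\leq 15\,\E[\OPT].
\end{equation}
If the strategy may depend on $\mu$, one can achieve $\E[\ALG]\leq 7\,\E[\OPT]$.
\end{thm}

The strategy in \eqref{main} uses no advance samples and solves two transportation problems of size at most $n\times n$ per request. We do not claim that the constants are optimal, but neither can be lowered below $e/2$. Indeed, if the servers are at mutual distance $1$ and $\mu$ is uniform on them, then $\E[\OPT]=n(1-1/n)^n$, while request $t$ lands on a used server with probability $(t-1)/n$. We do not treat the variant with more servers than requests.

The method comes from card guessing. For a signed measure $g$ of total mass zero, let
$$\|g\|=\sup\left\{\int f\,dg:\ f \mbox{ is $1$-Lipschitz}\right\}.$$
For nonempty $F\subseteq[n]$ put $\sigma_F=|F|^{-1}\sum_{j\in F}\delta_{s_j}$, and let $\sigma=\sigma_{[n]}$. The strategy of \cite{GGPW} spends the servers in uniformly random order. When $\mu=\sigma$, its expected cost is
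\begin{equation}\label{deck}
\sum_{t=1}^n\E\|\sigma_{D_t}-\sigma\|=\sum_{t=1}^n\frac1t\,\E\Big[\sup_f\sum_{j\in D_t}f(s_j)\Big],
\end{equation}
where $D_t$ is a uniformly random $t$-element subset of $[n]$, and $f$ is $1$-Lipschitz with $\int f\,d\sigma=0$. This is the value of a guessing game with complete feedback, as in Diaconis \& Graham \cite{DG}. The servers form a shuffled deck, $D_t$ consists of its last $t$ cards, and before each card is turned over the player names a function $f$ and then wins its value on that card.

Ottolini \& Steinerberger \cite{OS} evaluate the corresponding sum when the player names a type of card. They represent the remaining deck by independent random variables, bound the error made in doing so, and find that the centered numerator is proportional to $\sqrt{p(1-p)}$ when a fraction $p$ of the deck remains. The weight $1/t$ then produces the convergent integral $\int_0^1\sqrt{(1-p)/p}\,dp$ instead of a logarithm. We follow their plan. The independent counterpart of the numerator in \eqref{deck} is
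$$\Phi_k=\Phi_k(\mu)=\E\Big\|\sum_{i=1}^k\delta_{X_i}-\sum_{i=1}^k\delta_{Y_i}\Big\|,$$
the expected cost of the best matching between two independent samples of size $k$ from $\mu$. No asymptotic formula for $\Phi_k$ holds in this generality, and the following inequality takes the place of the binomial estimates of \cite{OS}.

\begin{thm}[Growth Inequality]
For every $(V,d)$, every $\mu$ and every $n\geq1$,
\begin{equation}\label{growth}
\sum_{k=1}^n\frac{\Phi_k}{k}\leq 3\,\Phi_n.
\end{equation}
\end{thm}

The constant cannot be less than $2$, since $\Phi_k\sim\sqrt{k/\pi}$ for two equally likely points at distance $1$. The inequality also depends on the particular norm. Suppose that $\mu$ is uniform on $n$ points and $\|g\|$ is replaced by $\max_x|g(\{x\})|$, the norm suited to ordinary card guessing. Then the left side is at least $(1-1/n)H_n$, while the usual bound on the fullest of $n$ bins shows that the right side is $O(\ln n/\ln\ln n)$.

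\section{Proof}
\subsection{Outline} Section \ref{strategy} describes the strategy and bounds its cost by two sums, one over the requests already seen and one over the servers still unused. Section \ref{reduction} bounds both in terms of the left side of \eqref{growth}. Section \ref{deterministic} is deterministic: it shows that the second differences of the matching cost form a tree metric. In Section \ref{independent} we average that metric in three ways and obtain a recursion for $\Phi_k$, which gives \eqref{growth}. Section \ref{conclusion} combines these steps.

We use two standard facts (see \cite{Villani}). By Kantorovich--Rubinstein duality, $\|\alpha-\beta\|$ is the least expected distance in a coupling of the probability measures $\alpha$ and $\beta$. Together with Birkhoff's theorem, this shows that the least cost $c(P,Q)$ of a perfect matching between two lists of points of equal length is
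\begin{equation}\label{duality}
c(P,Q)=\Big\|\sum_{x\in P}\delta_x-\sum_{y\in Q}\delta_y\Big\|.
\end{equation}
In particular, a point that occurs in both lists may be cancelled. We write $Q+y$ and $P-x$ for a list with one entry added or removed. Throughout,
$$\mu_t=\frac1t\sum_{i=1}^t\delta_{X_i}\qquad\mbox{and}\qquad M=\E[\OPT]=n\,\E\|\mu_n-\sigma\|.$$

\subsection{The strategy}\label{strategy}
Let $\alpha$ be a probability measure and let $F\subseteq[n]$ be nonempty. An optimal coupling of $\alpha$ and $\sigma_F$ provides probability distributions $K_{\alpha,F}(x,\cdot)$ on $F$ with the following property: if $x\sim\alpha$ and $j\sim K_{\alpha,F}(x,\cdot)$, then
\begin{equation}\label{kernel}
j \mbox{ is uniform on } F\qquad\mbox{and}\qquad \E[d(x,s_j)]=\|\alpha-\sigma_F\|.
\end{equation}
We fix a choice that depends only on $\alpha$ and $F$. For finitely supported $\alpha$, one can sort the atoms by their vectors of distances to the servers, merge atoms with equal vectors, and call a deterministic solver.

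Let $F_t$ be the set of unused servers when $X_t$ arrives. Using fresh randomness for each draw, the strategy proceeds as follows.
\begin{enumerate}
\item Draw $i_t\sim K_{\mu_t,[n]}(X_t,\cdot)$. This server need not be available.
\item Draw $j_t\sim K_{\sigma,F_t}(s_{i_t},\cdot)$ and assign server $j_t$ to $X_t$.
\end{enumerate}
Step (2) is the \textsc{fair-bias} rule of \cite{GGPW}, which expects independent uniform inputs. Step (1) manufactures such inputs. Its analysis is a backward conditioning of the kind used by Kesselheim, Radke, T\"onnis \& V\"ocking \cite{KRTV} for maximum weight matching.

\begin{lemma}\label{cost}
If $X_1,\dots,X_n$ are exchangeable, then
$$\E[\ALG]\leq\sum_{t=1}^n\E\|\mu_t-\sigma\|+\sum_{t=1}^n\E\|\sigma_{D_t}-\sigma\|.$$
\end{lemma}
\begin{proof}
By exchangeability and conditioning, we may assume that $X_t=r_{\tau(t)}$ for a fixed list $r_1,\dots,r_n$ and a uniformly random permutation $\tau$. Let $\mathcal G_t$ be generated by $\tau(t+1),\dots,\tau(n)$. Then $\mu_t,\dots,\mu_n$ and $X_{t+1},\dots,X_n$ are $\mathcal G_t$-measurable, and the conditional law of $X_t$ given $\mathcal G_t$ is $\mu_t$. By \eqref{kernel},
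\begin{equation}\label{firststep}
\E[d(X_t,s_{i_t})]=\E\|\mu_t-\sigma\|.
\end{equation}
Moreover, for $a_1,\dots,a_n\in[n]$,
$$\mathbb P(i_1=a_1,\dots,i_n=a_n)=\E\Big[\prod_{t=1}^nK_{\mu_t,[n]}(X_t,a_t)\Big].$$
Given $\mathcal G_t$, the factor with index $t$ has mean $1/n$ and all later factors are known. Conditioning on $\mathcal G_1,\mathcal G_2,\dots,\mathcal G_n$ in turn shows that the expectation is $n^{-n}$. Thus $i_1,\dots,i_n$ are independent and uniform on $[n]$.

The choices $j_1,\dots,j_{t-1}$ are functions of $i_1,\dots,i_{t-1}$ and of the randomness used in step (2). Given these choices, $s_{i_t}$ therefore has law $\sigma$. By \eqref{kernel}, $j_t$ is then uniform on $F_t$ and $d(s_{i_t},s_{j_t})$ has mean $\|\sigma-\sigma_{F_t}\|$. It follows that $F_t$ has the law of $D_{n-t+1}$, so
$$\E[d(s_{i_t},s_{j_t})]=\E\|\sigma_{D_{n-t+1}}-\sigma\|.$$
Add this to \eqref{firststep}, use the triangle inequality and sum over $t$.
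\end{proof}

When $\mu$ is known, we simply draw $j_t\sim K_{\mu,F_t}(X_t,\cdot)$, and we call the resulting cost $\ALG_\mu$. For independent requests, $X_t$ has law $\mu$ given the past. Hence $j_t$ is again uniform on $F_t$ and, as in \cite{GGPW},
\begin{equation}\label{known}
\E[\ALG_\mu]=\sum_{t=1}^n\E\|\sigma_{D_t}-\mu\|.
\end{equation}

\subsection{Reduction to independence}\label{reduction}
The set $D_t$ is a sample without replacement. In \cite{OS}, such a sample is represented by independent binomials conditioned on their sum. Here a convenient representation is supplied by the optimal matching itself.

\begin{lemma}\label{representation}
If $X_1,\dots,X_n$ are exchangeable, then $D_t$ can be coupled with them so that
$$\E\|\sigma_{D_t}-\mu_t\|\leq M/n.$$
\end{lemma}
\begin{proof}
Choose $\pi$ uniformly among the permutations attaining $\OPT$. The pairs $(X_i,\pi(i))$ are exchangeable. Hence $\pi$ is a uniformly random permutation and $\E[d(X_i,s_{\pi(i)})]=M/n$ for every $i$. Take $D_t=\{\pi(1),\dots,\pi(t)\}$. Then $\|\sigma_{D_t}-\mu_t\|\leq t^{-1}\sum_{i\leq t}d(X_i,s_{\pi(i)})$, and the claim follows.
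\end{proof}

\begin{lemma}\label{reduced}
For independent requests with law $\mu$,
$$\E[\ALG]\leq 3M+2\sum_{t=1}^n\frac{\Phi_t}{t}\qquad\mbox{and}\qquad \E[\ALG_\mu]\leq M+\sum_{t=1}^n\frac{\Phi_t}{t}.$$
\end{lemma}
\begin{proof}
An empirical measure has mean $\mu$, so Jensen's inequality gives
$$\E\|\mu_t-\mu\|\leq\frac{\Phi_t}{t}\qquad\mbox{and}\qquad\|\mu-\sigma\|\leq\E\|\mu_n-\sigma\|=\frac Mn.$$
Together with Lemma \ref{representation} and the triangle inequality, these yield
\begin{align*}
\E\|\mu_t-\sigma\|&\leq\Phi_t/t+M/n,\\
\E\|\sigma_{D_t}-\mu\|&\leq\Phi_t/t+M/n,\\
\E\|\sigma_{D_t}-\sigma\|&\leq\Phi_t/t+2M/n.
\end{align*}
Insert these bounds into Lemma \ref{cost} and \eqref{known}.
\end{proof}

Sums of this kind also govern the simulation strategy of Chen, Kanoria, Kumar \& Zhang \cite{CKKZ}, who estimate them through rates of convergence of empirical optimal transport. Our task is to bound the sum without knowing any such rate.

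\subsection{Two facts about matchings}\label{deterministic}
In this section $V$ is finite and $k\geq1$. Fix lists $P=(x_1,\dots,x_{k+1})$ and $N=(y_1,\dots,y_{k-1})$ in $V$. The second list is two points short, and for $x,y\in V$ we set
\begin{equation}\label{defT}
h(x,y)=c(P,N+x+y),\qquad T(x,y)=h(x,x)+h(y,y)-2h(x,y).
\end{equation}
We need the following classical characterization of tree metrics.

\begin{thm}[Buneman \cite{Buneman}]
Let $V$ be finite and let $T:V\times V\to\mathbb R$ be symmetric and zero on the diagonal. Suppose that for all $x,y,z,w\in V$, not necessarily distinct,
\begin{equation}\label{fourpoint}
T(x,y)+T(z,w)\leq\max\{T(x,z)+T(y,w),\,T(x,w)+T(y,z)\}.
\end{equation}
Then $V$ can be mapped to the vertices of a finite tree with positive edge lengths so that $T(x,y)$ is the distance between the images of $x$ and $y$.
\end{thm}

Taking $z=w$ in \eqref{fourpoint} shows that $T$ is a pseudometric, and points at distance zero have the same image. The first half of the next proof is known: it is the exchange property that makes assignment costs a valuated matroid \cite{DW}, and the connection between such properties and tree metrics is developed by Hirai \& Murota \cite{HM}. We also need to know where $P$ lies in the tree.

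\begin{lemma}\label{tree}
There are a family $\mathcal A$ of subsets of $V$ and numbers $\ell_A>0$ such that
\begin{equation}\label{cuts}
T(x,y)=\sum_{A\in\mathcal A}\ell_A\,|1_A(x)-1_A(y)|\qquad\mbox{for all }x,y\in V,
\end{equation}
and such that, for each $A\in\mathcal A$, both $A$ and $V\setminus A$ contain an entry of $P$.
\end{lemma}
\begin{proof}
Color an optimal matching for $h(x,y)$ red and one for $h(z,w)$ blue. We regard the entries of $P$ and $N$ and the four points $x,y,z,w$ as distinct vertices, even if their locations agree. Every vertex of $P$ or $N$ meets one edge of each color. The vertices $x,y$ meet only a red edge, and $z,w$ meet only a blue edge. The alternating path starting at $x$ always enters $P$ by a red edge and leaves it by a blue edge, so it ends at $z$ or $w$. Exchange the colors along this path. If it ends at $z$, we obtain matchings of $P$ with $N+y+z$ and with $N+x+w$, of the same total cost as before. The other case is symmetric. Therefore
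$$h(x,y)+h(z,w)\geq\min\{h(x,z)+h(y,w),\,h(x,w)+h(y,z)\},$$
which is equivalent to \eqref{fourpoint}. Each edge of the resulting tree divides $V$ into two parts $A$ and $V\setminus A$. Discarding the edges for which a part is empty, and adding the lengths of edges that give the same division, we obtain \eqref{cuts}.

Now let $z\in V$. In an optimal matching of $P$ with $N+z+z$, let $x$ and $x'$ be the entries of $P$ matched to the two copies of $z$. Deleting edges and their endpoints from an optimal matching leaves an optimal matching. By the cancellation in \eqref{duality},
\begin{align*}
h(z,x)&=c(P-x,N+z)=h(z,z)-d(x,z),\\
h(z,x')&=c(P-x',N+z)=h(z,z)-d(x',z),\\
h(x,x')&=c(P-x-x',N)=h(z,z)-d(x,z)-d(x',z).
\end{align*}
Consequently,
$$T(x,z)+T(z,x')-T(x,x')=2\big(h(z,z)-h(z,x)-h(z,x')+h(x,x')\big)=0.$$
In \eqref{cuts}, a set $A$ contributes $2\ell_A$ to the left side if it separates $z$ from both $x$ and $x'$, and contributes zero otherwise. Hence, for every $A\in\mathcal A$, the part containing $z$ also contains $x$ or $x'$. Since $z$ was arbitrary and both parts are nonempty, the lemma follows.
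\end{proof}

The second fact bounds from below the cost of using a point twice.

\begin{lemma}\label{doubling}
For any lists $P=(x_1,\dots,x_{k+1})$ and $Q=(y_1,\dots,y_k)$,
$$\sum_{j=1}^kc(P,Q+y_j)\geq\sum_{i=1}^{k+1}c(P-x_i,Q).$$
\end{lemma}
\begin{proof}
Superimpose $k$ optimal matchings, one for each term on the left, identifying the extra copy of $y_j$ with $y_j$. This gives a bipartite multigraph in which each $x_i$ has degree $k$ and each $y_j$ has degree $k+1$. By K\H{o}nig's edge coloring theorem, its edges can be partitioned into $k+1$ matchings. Each of these covers all of $Q$ and so misses exactly one $x_i$. Each $x_i$ is missed exactly once, because it has degree $k$. The edges thus form one perfect matching of $P-x_i$ with $Q$ for every $i$.
\end{proof}

\subsection{The independent case}\label{independent}
Put $\Phi_0=0$ and $\Delta_k=\Phi_{k+1}-\Phi_k$. The measures $\delta_{X_i}-\delta_{Y_i}$ are independent with mean zero, so $\Delta_k\geq0$ by Jensen's inequality. The average of $k+1$ of these measures is the mean of the $k+1$ averages that omit one of them. Convexity of the norm therefore gives
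\begin{equation}\label{monotone}
\frac{\Phi_{k+1}}{k+1}\leq\frac{\Phi_k}{k}\qquad\mbox{for }k\geq1.
\end{equation}
This bounds the growth of $\Phi_k$ from above. The next lemma bounds it from below.

\begin{lemma}\label{recursion}
If $\mu$ has finite support, then for every $k\geq1$,
\begin{equation}\label{rec}
\frac{\Phi_k}{k}\leq\Delta_k+\frac32\,\Delta_{k-1}+\frac12\big((k+1)\Delta_k-k\Delta_{k-1}\big).
\end{equation}
\end{lemma}
\begin{proof}
We may take $V$ to be the support of $\mu$. Let $X_1,\dots,X_{k+1}$, $Y_1,\dots,Y_{k-1}$, $Z,Z'$ be independent with law $\mu$. Define $h$ and $T$ by \eqref{defT}, with $P=(X_1,\dots,X_{k+1})$ and $N=(Y_1,\dots,Y_{k-1})$.

\smallskip
\textbf{Three averages.} Cancelling common points as in \eqref{duality}, we find
\begin{align*}
\E[h(X_1,X_2)]&=\Phi_{k-1},&\E[h(X_1,Z)]&=\Phi_k,\\
\E[h(X_1,X_1)]&=\Phi_k,&\E[h(Z,Z')]&=\Phi_{k+1}.
\end{align*}
For the third identity, note that $h(X_1,X_1)=c(P-X_1,N+X_1)$ and that these two lists are independent samples of size $k$. Define $b$ by $\E[h(Z,Z)]=\Phi_k+b$. Taking expectations in Lemma \ref{doubling} with $Q=N+Z$ gives $k(\Phi_k+b)\geq(k+1)\Phi_k$, that is,
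\begin{equation}\label{b}
b\geq\Phi_k/k.
\end{equation}
By the definition of $T$,
\begin{equation}\label{averages}
\E[T(X_1,X_2)]=2\Delta_{k-1},\quad\E[T(Z,Z')]=2(b-\Delta_k),\quad\E[T(X_1,Z)]=b.
\end{equation}

Let $\mathcal A$ and $\ell_A$ be given by Lemma \ref{tree}. They depend on $P$ and $N$, but not on $Z,Z'$. For $A\in\mathcal A$ put
$$p_A=\frac{|\{i:X_i\in A\}|}{k+1}\qquad\mbox{and}\qquad q_A=\mu(A).$$
Average \eqref{cuts} over all $(k+1)^2$ pairs $(X_i,X_j)$, then over $(Z,Z')$, and then over the pairs $(X_i,Z)$. Since $T$ does not depend on the order of the entries of $P$ and vanishes on the diagonal, \eqref{averages} becomes
\begin{align}
\E\sum_A\ell_A\,p_A(1-p_A)&=\frac{k}{k+1}\,\Delta_{k-1},\label{pp}\\
\E\sum_A\ell_A\,q_A(1-q_A)&=b-\Delta_k,\label{qq}\\
\E\sum_A\ell_A\big(p_A(1-q_A)+q_A(1-p_A)\big)&=b.\label{pq}
\end{align}
Subtracting \eqref{pp} and \eqref{qq} from \eqref{pq} eliminates $b$ and leaves
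\begin{equation}\label{energy}
\E\sum_A\ell_A\,(p_A-q_A)^2=\frac{(k+1)\Delta_k-k\Delta_{k-1}}{k+1}.
\end{equation}
This identity controls the difference between the empirical and the true measure of the sets $A$, even though these sets are chosen by the sample.

\smallskip
\textbf{Comparing the averages.} Fix $A\in\mathcal A$ and write $p=p_A$, $q=q_A$. By the last assertion of Lemma \ref{tree}, we have $1/(k+1)\leq p\leq k/(k+1)$. Hence
$$p(1-p)\geq\frac{k}{(k+1)^2}\geq\frac1{k+3}.$$
Using $|u|\leq\frac{1}{2(k+3)}+\frac{k+3}{2}u^2$ with $u=q-p$, we obtain
\begin{align*}
q(1-q)&=p(1-p)+(1-2p)(q-p)-(q-p)^2\\
&\leq p(1-p)+\frac1{2(k+3)}+\frac{k+1}{2}(q-p)^2\\
&\leq\frac32\,p(1-p)+\frac{k+1}{2}(q-p)^2.
\end{align*}
Multiply by $\ell_A$, sum over $A$ and take expectations. By \eqref{pp}, \eqref{qq}, \eqref{energy} and $\Delta_{k-1}\geq0$,
$$b-\Delta_k\leq\frac32\,\Delta_{k-1}+\frac12\big((k+1)\Delta_k-k\Delta_{k-1}\big).$$
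Together with \eqref{b}, this is \eqref{rec}.
\end{proof}

\begin{proof}[Proof of the Growth Inequality]
The case $n=1$ is trivial, so let $n\geq2$. Suppose first that $\mu$ has finite support. Every term on the right of \eqref{rec} telescopes, and
$$\sum_{k=1}^{n-1}\frac{\Phi_k}{k}\leq(\Phi_n-\Phi_1)+\frac32\,\Phi_{n-1}+\frac12\big(n\Delta_{n-1}-\Phi_1\big).$$
We have $\Phi_{n-1}\leq\Phi_n$, and \eqref{monotone} gives both $n\Delta_{n-1}\leq\Phi_n$ and $\Phi_n/n\leq\Phi_1$. Adding the term $k=n$ therefore yields \eqref{growth}.

A general $\mu$ with finite first moment is a limit, in the norm $\|\cdot\|$, of finitely supported probability measures $\nu$ (see \cite[Theorem 6.18]{Villani}). Coupling the samples point by point shows that $|\Phi_k(\mu)-\Phi_k(\nu)|\leq2k\|\mu-\nu\|$. Thus \eqref{growth} passes to the limit.
\end{proof}

\subsection{Proof of the Main Result}\label{conclusion}
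\begin{proof}
Two independent samples of size $n$ can be matched to each other by matching both of them to the servers. Hence $\Phi_n\leq2M$, and the Growth Inequality gives
$$\sum_{t=1}^n\frac{\Phi_t}{t}\leq3\,\Phi_n\leq6M.$$
By Lemma \ref{reduced},
$$\E[\ALG]\leq3M+12M=15M\qquad\mbox{and}\qquad\E[\ALG_\mu]\leq M+6M=7M.$$
Since $M=\E[\OPT]$, both claims are proved.
\end{proof}

\begin{remark*}
For a fixed list of requests in random order, where a bounded ratio is impossible, the same strategy has an additive error that depends only on the servers:
$$\E[\ALG]\leq\OPT+6\,\Phi_n(\sigma).$$
Indeed, Lemmas \ref{cost} and \ref{representation} give $\E[\ALG]\leq\OPT+2\sum_t\E\|\sigma_{D_t}-\sigma\|$. We bound the summands by Hoeffding's comparison of sampling with and without replacement \cite{Hoeffding}. Draw independent uniform elements of $[n]$ and let $D_t$ consist of the first $t$ distinct values. Given $D_t$, each of the first $t$ draws is uniform on $D_t$, so the empirical measure of the corresponding servers has conditional mean $\sigma_{D_t}$. Jensen's inequality now gives $\E\|\sigma_{D_t}-\sigma\|\leq\Phi_t(\sigma)/t$, and it remains to apply \eqref{growth} to $\sigma$.
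\end{remark*}

\end{document}
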